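\documentclass{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dr}{\overleftrightarrow{r}}
\newcommand{\tr}{\overrightarrow{r}}
\newcommand{\DK}{\overleftrightarrow{K}}

\title{The directed Ramsey number of every out-tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The directed Ramsey number of an oriented tree $T$ is the least $N$ such that every red/blue colouring of the arcs of the complete digraph on $N$ vertices contains a monochromatic copy of $T$. It was found for directed paths in 1973, but for general out-trees it has been known only up to a constant factor. We determine it for every out-tree. If $T$ has $n$ vertices, then the answer is $2n-3$, except for some stars, where it is $2n-2$. The special case in which opposite arcs have the same colour gives the Burr--Erd\H{o}s conjecture on trees. We also show that the bound does not extend to all oriented trees, some of which require $20n/9-O(1)$ vertices.
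\end{abstract}

\section{Introduction}

The Ramsey number $R(H)$ of a graph $H$ is the least $N$ for which every red/blue colouring of the edges of $K_N$ contains a monochromatic copy of $H$. Trees are among the few graphs for which one can hope for sharp general bounds. Gerencs\'er and Gy\'arf\'as~\cite{GG} determined the Ramsey numbers of paths in 1967. In 1976, Burr and Erd\H{o}s~\cite{BE} conjectured that stars have the largest Ramsey number among $n$-vertex trees, that is, $R(T)\le 2n-2$ always and $R(T)\le 2n-3$ when $n$ is odd. Zhao~\cite{Zhao} proved the first inequality for large $n$. The conjecture now follows from the Erd\H{o}s--S\'os conjecture, proved in 2026 by GPT-6 Astra, together with the description of its extremal graphs by Riordan and Scott~\cite{RS}.

Here we study the corresponding problem for digraphs, which goes back to Harary and Hell~\cite{HH} and Bermond~\cite{Bermond}. Let $\DK_N$ be the digraph on $N$ vertices with both arcs between each pair. For oriented trees $S$ and $T$, the \emph{directed Ramsey number} $\dr(S,T)$ is the least $N$ such that every red/blue colouring of the arcs of $\DK_N$ contains a red $S$ or a blue $T$. Opposite arcs may have different colours. We write $\dr(T)=\dr(T,T)$. In 1973, Gy\'arf\'as and Lehel~\cite{GL} and Williamson~\cite{Williamson} showed that the directed path on $n\ge3$ vertices has directed Ramsey number $2n-3$ (see also Raynaud~\cite{Raynaud}). A linear bound for all oriented trees was obtained only in 2019, by Buci\'c, Letzter and Sudakov~\cite{BLS}. Their proof reduces the problem to \emph{out-trees}, in which all arcs point away from a root, and their converses, \emph{in-trees}. Very recently, Lu and Chen~\cite[Theorem~3 and Lemma~7]{LC} proved that $\dr(T)\le 2^{26}(n-1)$ for every oriented tree on $n\ge2$ vertices, and that $\dr(T)\le256(n-1)$ for out-trees. These results leave the following problem open, even for out-trees.

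\begin{question}\label{q:main}
What is the directed Ramsey number of an $n$-vertex oriented tree? In particular, is it at most $2n-2$?
\end{question}

There are several reasons to expect the bound $2n-2$. It appears in Sumner's conjecture that every tournament on $2n-2$ vertices contains every $n$-vertex oriented tree, which was proved for out-trees by Havet and Thomass\'e~\cite{HT} and for large $n$ by K\"uhn, Mycroft and Osthus~\cite{KMO}. Moreover, directed forms of the Erd\H{o}s--S\'os theorem, applied to the majority colour, give this bound when $T$ is antidirected~\cite{RS,SSW} or when each vertex has equal red in-degree and red out-degree~\cite{MV}. In general, however, the majority colour is the wrong place to look. Arrange in a row one red copy of $\DK_{2q^2}$ and $q^2$ blue copies of $\DK_q$, and colour the remaining arcs red if they point forwards and blue otherwise. There are more than $q^3$ vertices and most arcs are red, but no red directed path has more than $3q^2$ vertices.

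We answer Question~\ref{q:main} for all out-trees, with no condition on their order or degrees. Reversing all arcs gives the same answer for in-trees. By a \emph{star} we mean any orientation of $K_{1,n-1}$.

\begin{theorem}\label{thm:main}
Let $T$ be an out-tree on $n\ge2$ vertices. If $T$ is a star, and either its root is its centre or $n$ is even, then $\dr(T)=2n-2$. In all other cases, $\dr(T)=2n-3$.
\end{theorem}

Giving opposite arcs the same colour and rooting a tree at a leaf, we recover the Burr--Erd\H{o}s conjecture for both parities. Our proof does not use the Erd\H{o}s--S\'os theorem. We derive Theorem~\ref{thm:main} from a result for two different trees.

\begin{theorem}\label{thm:asym}
If $S$ and $T$ are out-trees with at least two vertices each, then
\[|S|+|T|-3\le\dr(S,T)\le|S|+|T|-2.\]
If neither $S$ nor $T$ is a star, then $\dr(S,T)=|S|+|T|-3$.
\end{theorem}

For the lower bound, take disjoint sets $V_1$ and $V_2$ of sizes $|S|-2$ and $|T|-2$. Colour an arc red if its head is in $V_1$ and blue if its head is in $V_2$. Every vertex of a red out-tree other than the root lies in $V_1$, so there is no red $S$. For the same reason there is no blue $T$.

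For arbitrary orientations, the second part of Question~\ref{q:main} has a negative answer, even for trees of bounded degree.

\begin{theorem}\label{thm:counter}
For all integers $d\ge1$ and $n\ge18d+4$, there is an $n$-vertex oriented tree $T$ with maximum degree $16d+1$ and $\dr(T)\ge2n+4d-7$. In particular, for every $n\ge22$ there is an $n$-vertex oriented tree $T$ with $\dr(T)\ge20n/9-12$.
\end{theorem}

Our method also applies to more colours. Let $\dr(T_1,\dots,T_k)$ be the least $N$ such that every $k$-colouring of the arcs of $\DK_N$ contains $T_i$ in colour $i$ for some $i$. Define $\tr(T_1,\dots,T_k)$ in the same way, with $\DK_N$ replaced by an arbitrary $N$-vertex tournament.

\begin{theorem}\label{thm:multi}
For $i\in\{1,\dots,k\}$, let $T_i$ be an out-tree with $m_i\ge1$ arcs. Then
\[\tr(T_1,\dots,T_k)\le2m_1\cdots m_k,\]
and, if $k\ge2$,
\[\dr(T_1,\dots,T_k)\le(m_1+m_2-1)\,m_3\cdots m_k+1.\]
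\end{theorem}

For $k=1$, the first bound is the theorem of Havet and Thomass\'e. Its constant $2$ is optimal for every $k$. To see this, let $T_1$ be a star rooted at its centre and let the other trees be directed paths. For each integer vector $(p_2,\dots,p_k)$ with $1\le p_i\le m_i$, take a regular tournament on $2m_1-1$ vertices in colour $1$. Direct all remaining arcs according to the lexicographic order, and colour each by the first coordinate in which its two vectors differ. This variant of a construction from~\cite{GL} has $(2m_1-1)m_2\cdots m_k$ vertices and no $T_i$ in colour $i$.

Yuster~\cite{Yuster} asked how large $\tr(T,\dots,T)$ can be for an $n$-vertex oriented tree $T$. The directed path gives $(n-1)^k+1$~\cite{GL}, so for out-trees Theorem~\ref{thm:multi} answers this within a factor of $2$ for all $k$ and $n$. The earlier bounds in~\cite{BLS,LC} lose a factor depending on $k$, which is $2^{12k}k!$ in~\cite{LC}. On the other hand, they apply to all oriented trees, and those of~\cite{LC} are stronger than ours when the directed paths in $T$ are sufficiently short.

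We now outline the proofs. We embed out-trees greedily, always choosing the earliest available vertex in a fixed order. Havet and Thomass\'e~\cite{HT} did this in tournaments using a median order, in which each vertex sends arcs to at least half of every interval immediately following it. We replace the median order by a fractional order, in which each vertex is spread over $[0,1]$, and we replace the proportion one half by a function $\rho$ adapted to the colouring. Looking forwards from any of its positions, a vertex sees at least as many red out-neighbours as $\rho$ prescribes. Looking backwards, it sees at most that many, and hence many blue out-neighbours. We find such an order with Brouwer's fixed point theorem. We then embed forwards in red and backwards in blue. If both attempts fail, the numbers of vertices that they use add up to at least $N+1$. An analysis of the case of equality gives the exact result.

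The idea of charging a failed greedy embedding to a sequence of vertex weightings, with total weight at most one at each vertex, appears in the work of Lu and Chen~\cite[Lemmas~4 and~5]{LC}, who obtain their weightings from the minimax theorem. Brouwer's theorem has also been used, for a different purpose, to embed trees in tournaments~\cite{FewLeaves}.

Section~\ref{sec:prelim} contains notation and elementary tools. We construct the fractional orders in Section~\ref{sec:orders}, study the case of equality in Section~\ref{sec:equality}, and treat additional colours in Section~\ref{sec:colours}. The four theorems are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:remarks} lists some problems that remain open.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Our digraphs are finite and have no loops or parallel arcs, but may have opposite arcs. We write $uv$ for the arc from $u$ to $v$, $N^+(u)$ for the out-neighbourhood of $u$, and $d^+(u)=|N^+(u)|$. A vertex $u$ \emph{dominates} a set $X$ if $X\setminus\{u\}\subseteq N^+(u)$. A \emph{clique} is a set that is dominated by each of its vertices.

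We write $[q]=\{1,\dots,q\}$. For a function $w$ on vertices, let $w(X)=\sum_{v\in X}w(v)$. For a function $g$ on $[0,1]$ and $s\le t$, let $g[s,t]=g(t)-g(s)$.

\subsection{Tools from convexity}
The first tool follows by applying Brouwer's theorem to the map that sends $x$ to the point of $\mathcal P$ nearest to $x-c(x)$.

\begin{lemma}[Hartman and Stampacchia~\cite{HS}]\label{lem:fixed}
Let $\mathcal P\subseteq\mathbb R^d$ be nonempty, compact and convex, and let $c:\mathcal P\to\mathbb R^d$ be continuous. Then some $x\in\mathcal P$ satisfies $\langle c(x),x\rangle\le\langle c(x),y\rangle$ for all $y\in\mathcal P$.
\end{lemma}

For a nonempty finite set $V$, let $\mathcal P(V,q)$ be the polytope of nonnegative $V\times[q]$ matrices with all row sums equal to $1$ and all column sums equal to $|V|/q$. The second tool is linear programming duality, with complementary slackness, for this polytope.

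\begin{lemma}\label{lem:dual}
If $x$ minimises $\langle c,\cdot\rangle$ over $\mathcal P(V,q)$, then there are reals $(\alpha_v)_{v\in V}$ and $(\beta_j)_{j\in[q]}$ such that $c_{vj}\ge\alpha_v+\beta_j$ for all $v$ and $j$, with equality whenever $x_{vj}>0$.
\end{lemma}

\subsection{Greedy embeddings}
Let $D$ be a digraph, and let $\kappa:V(D)\to[0,1)$ be a function that takes the value $0$. A \emph{$\kappa$-greedy run} for an out-tree $T$ is the following procedure. List the vertices of $T$ in any order in which parents precede their children. Map the root to any vertex $v$ with $\kappa(v)=0$. Map each later vertex to an unused out-neighbour of the image of its parent, choosing one that minimises $\kappa$ and breaking ties arbitrarily.

If the image $x$ of the parent has no unused out-neighbour, we say that the run \emph{fails at $x$}. The set $X$ of used vertices then satisfies $|X|\le|T|-1$.

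\begin{lemma}\label{lem:chain}
Suppose that a $\kappa$-greedy run fails at $x$ with used set $X$. Then there are $r\ge0$ and $x_0,\dots,x_r\in X$ with $x_r=x$ such that the following hold, where $t_j=\kappa(x_j)$ for $0\le j\le r$ and $t_{r+1}=1$.
\begin{enumerate}
\item[\upshape(i)] $0=t_0<t_1<\dots<t_{r+1}$.
\item[\upshape(ii)] For $0\le j\le r$, every $v\in N^+(x_j)$ with $\kappa(v)<t_{j+1}$ belongs to $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct the sequence backwards, starting with $x$, all of whose out-neighbours lie in $X$. Suppose that we have reached $y\in X$. If $\kappa(y)=0$, we stop. Otherwise, consider the path from the root to $y$ in the embedded part of $T$, and let $y'$ be its last vertex with $\kappa(y')<\kappa(y)$. The successor of $y'$ on this path was chosen greedily and has $\kappa$-value at least $\kappa(y)$. Hence every $v\in N^+(y')$ with $\kappa(v)<\kappa(y)$ had already been used. We put $y'$ before $y$ and continue. The process ends because $\kappa$ decreases at each step.
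\end{proof}

\section{Embedding out-trees using fractional orders}\label{sec:orders}

In this section we construct the orders that guide our greedy runs, and we bound the number of vertices used by a run that fails.

\begin{definition}
A \emph{fractional order} of a nonempty finite set $V$ is a family $F=(F_v)_{v\in V}$ of nondecreasing functions $F_v:[0,1]\to[0,1]$ such that $\sum_{v\in V}F_v(t)=|V|\,t$ for all $t$. A point $t\in[0,1]$ is a \emph{position} of $v$ if there is no neighbourhood of $t$ in $[0,1]$ on which $F_v$ is constant.
\end{definition}

One should think of $F_v(t)$ as the fraction of $v$ that is placed before $t$. Each $F_v$ is $|V|$-Lipschitz, with $F_v(0)=0$ and $F_v(1)=1$. We write $F_X=\sum_{v\in X}F_v$. The positions of $v$ form a nonempty closed set, and we denote the first of them by $f(v)$. Thus $F_v(t)>0$ if and only if $t>f(v)$. In particular, $f(v)<1$ for all $v$, and $f(v)=0$ for some $v$.

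\begin{definition}
Let $A=(a_{uv})$ be a $V\times V$ matrix, let $F$ be a fractional order of $V$, and let $\rho:[0,1]\to\mathbb R$ be a Lipschitz function with $\rho(0)=0$. For $u\in V$, put
\[z_u=\sum_{v\in V}a_{uv}F_v\qquad\text{and}\qquad\sigma_u=z_u-\rho.\]
We call $\sigma_u$ the \emph{slack} of $u$. The pair $(F,\rho)$ is \emph{$A$-balanced} if, for every $u\in V$, every position of $u$ minimises $\sigma_u$ over $[0,1]$. The \emph{value} of the pair is $\rho(1)$.
\end{definition}

\begin{proposition}\label{prop:exist}
For every $V\times V$ matrix $A$ with entries in $[0,1]$, there is an $A$-balanced pair.
\end{proposition}

\begin{proof}
Let $N=|V|$ and fix $q\in\mathbb N$. For $x\in\mathcal P(V,q)$, define
\[c_{uj}(x)=\sum_{v\in V}a_{uv}\sum_{i\le j}x_{vi}\qquad(u\in V,\ j\in[q]).\]
By Lemma~\ref{lem:fixed}, some $x$ minimises $\langle c(x),\cdot\rangle$ over $\mathcal P(V,q)$. Take $\alpha_u$ and $\beta_j$ from Lemma~\ref{lem:dual}. After adding a constant to every $\alpha_u$ and subtracting it from every $\beta_j$, we may assume that $\max_u\alpha_u=0$.

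Set $F^q_v(j/q)=\sum_{i\le j}x_{vi}$ for $0\le j\le q$, and interpolate linearly. This defines a fractional order $F^q$. Put
\[z^q_u=\sum_{v\in V}a_{uv}F^q_v,\qquad\rho^q=\min_{u\in V}\,(z^q_u-\alpha_u),\qquad\sigma^q_u=z^q_u-\rho^q.\]
The functions $z^q_u$ and $\rho^q$ are $N$-Lipschitz, $\rho^q(0)=0$, and $\sigma^q_u\ge\alpha_u$ on $[0,1]$. If $x_{uj}>0$, then for every $v\in V$ we have
\[z^q_u(j/q)-\alpha_u=c_{uj}(x)-\alpha_u=\beta_j\le c_{vj}(x)-\alpha_v=z^q_v(j/q)-\alpha_v,\]
and so $\sigma^q_u(j/q)=\alpha_u$. Thus $j/q$ minimises $\sigma^q_u$ whenever $x_{uj}>0$.

By the Arzel\`a--Ascoli theorem, there is a sequence of values $q\to\infty$ along which $F^q$ and $\rho^q$ converge uniformly. The limits are a fractional order $F$ and a Lipschitz function $\rho$ with $\rho(0)=0$. Let $t$ be a position of $u$ in $F$, and let $\varepsilon>0$. For all large $q$ in the sequence, $F^q_u$ is not constant on $[t-\varepsilon,t+\varepsilon]\cap[0,1]$. Hence $x_{uj}>0$ for some $j$ with $|j/q-t|\le\varepsilon+1/q$, and therefore
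\[\sigma^q_u(t)\le\min\sigma^q_u+2N(\varepsilon+1/q).\]
Letting $q\to\infty$ and then $\varepsilon\to0$ shows that $t$ minimises $\sigma_u$.
\end{proof}

A balanced pair, read backwards, gives a balanced pair for a complementary matrix. This is what links the two colours.

\begin{lemma}\label{lem:reverse}
Let $w:V\to\mathbb R$, and let $A$ and $B$ be $V\times V$ matrices with $a_{uv}+b_{uv}=w(v)$ for all $u,v\in V$. If $(F,\rho)$ is $A$-balanced with slacks $\sigma_u$, then there is a $B$-balanced pair of value $w(V)-\rho(1)$ whose slacks are
\[\tilde\sigma_u(t)=\sigma_u(1-t)-\sigma_u(1).\]
\end{lemma}

\begin{proof}
Let $\tilde F_v(t)=F_v[1-t,1]$ and $\tilde\rho(t)=\sum_vw(v)\tilde F_v(t)-\rho[1-t,1]$. Then $\tilde F$ is a fractional order, $\tilde\rho$ is Lipschitz, $\tilde\rho(0)=0$ and $\tilde\rho(1)=w(V)-\rho(1)$. Moreover,
\[\sum_vb_{uv}\tilde F_v(t)-\tilde\rho(t)=\rho[1-t,1]-z_u[1-t,1]=\sigma_u(1-t)-\sigma_u(1).\]
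Since $t$ is a position of $u$ in $\tilde F$ exactly when $1-t$ is a position of $u$ in $F$, the pair $(\tilde F,\tilde\rho)$ is $B$-balanced.
\end{proof}

\subsection{The embedding lemma}
For a digraph $D$, let $A_D$ be its adjacency matrix with every diagonal entry replaced by $1/2$. For this matrix,
\[z_u=\tfrac12F_u+F_{N^+(u)}.\]
Given a balanced pair, call $\kappa:V\to[0,1)$ \emph{admissible} if, for every $u$, we have $\kappa(u)\le f(u)$ and the point $\kappa(u)$ minimises $\sigma_u$. The function $f$ is admissible, and every admissible function takes the value $0$.

\begin{lemma}\label{lem:embed}
Let $(F,\rho)$ be $A_D$-balanced and let $\kappa$ be admissible. If a $\kappa$-greedy run in $D$ fails at $x$ with used set $X$, then
\[|X|\ge\rho(1)+\tfrac12.\]
If equality holds and $\kappa=f$, then $f(x)=0$.
\end{lemma}

\begin{proof}
Take $x_0,\dots,x_r$ and $t_0,\dots,t_{r+1}$ from Lemma~\ref{lem:chain}, and fix $0\le j\le r$. Since $t_j$ minimises $\sigma_{x_j}$, we have $\rho[t_j,t_{j+1}]\le z_{x_j}[t_j,t_{j+1}]$. Every $v\in N^+(x_j)\setminus X$ satisfies $f(v)\ge\kappa(v)\ge t_{j+1}$, and so $F_v(t_{j+1})=0$. As $F_{x_j}(t_j)=0$, it follows that
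\[\rho[t_j,t_{j+1}]\le z_{x_j}[t_j,t_{j+1}]\le F_X[t_j,t_{j+1}]-\tfrac12F_{x_j}(t_{j+1}).\]
Summing over $j$ gives
\[\rho(1)\le|X|-\frac12\sum_{j=0}^rF_{x_j}(t_{j+1}).\]
The last term of the sum is $F_x(1)=1$, which proves the bound. If $\kappa=f$ and $f(x)>0$, then $r\ge1$ and $F_{x_0}(t_1)>0$, so the bound is strict.
\end{proof}

In particular, if $D$ does not contain an out-tree $S$, then every $A_D$-balanced pair has value at most $|S|-3/2$.

\section{The case of equality}\label{sec:equality}

We now describe what happens when the value is exactly $|S|-3/2$.

\begin{proposition}\label{prop:equality}
Let $S$ be an out-tree that is not a star, and let $D$ be a digraph with no copy of $S$. Suppose that $(F,\rho)$ is $A_D$-balanced and has value $|S|-3/2$. Let
\[W=\{u\in V(D):\sigma_u(t)\ge0\text{ for all }t\in[0,1]\}.\]
Then $W$ is nonempty, and $\sigma_u(1)=0$ for all $u\in W$. Moreover, $W$ can be partitioned into cliques of size at least three with no arcs between them.
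\end{proposition}

\begin{proof}
Let $s=|S|$ and $Z=\{u:f(u)=0\}$. Since $\sigma_u(0)=0$ for all $u$, we have $\emptyset\ne Z\subseteq W$. Also,
\begin{equation}\label{eq:degree}
\sigma_u(1)=d^+(u)-(s-2)\qquad\text{for all }u\in V(D),
\end{equation}
so every vertex of $W$ has out-degree at least $s-2$.

Call $\tau>0$ \emph{early} if $\tau<f(u)$ for all $u\notin Z$. For such $\tau$, we have $F_u(\tau)>0$ exactly when $u\in Z$. Every $x\in Z$ has an early position $\tau$, since otherwise $F_x$ would be constant on some interval $(0,\varepsilon)$, and hence zero there by continuity. Both $0$ and $\tau$ then minimise $\sigma_x$, so $\sigma_x(\tau)=0$.

Let $\ell$ be a vertex of $S$ farthest from the root, let $p$ be its parent, and let $P_0$ be the path from the root to $p$. As $S$ is not a star, $|P_0|\ge2$. If $|P_0|\ge3$, put $P=P_0$. If $|P_0|=2$, then the root has a child $p'\ne p$, again because $S$ is not a star, and we let $P$ be the subtree formed by the root, $p$ and $p'$. In both cases $|P|\ge3$, $\ell\notin V(P)$, and $p$ has no child in $P$.

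\begin{claim}\label{cl:dominate}
Let $Q\in\{P_0,P\}$ and let $\psi$ be an embedding of $Q$ in $D[W]$. Then $\psi(p)$ has out-degree $s-2$ in $D$ and dominates the image of $\psi$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\kappa=0$ on $W$ and $\kappa=f$ elsewhere. Then $\kappa$ is admissible, and $\psi$ is the beginning of a $\kappa$-greedy run for $S$. Continue this run, leaving $\ell$ until last. It must fail, and by Lemma~\ref{lem:embed} its used set $X$ has size $s-1$. Thus only $\ell$ remains, and the run fails at $x=\psi(p)$. Now $N^+(x)\subseteq X\setminus\{x\}$ and $d^+(x)\ge s-2$, so $N^+(x)=X\setminus\{x\}$.
\end{proof}

\begin{claim}\label{cl:clique}
The image of every embedding of $P$ in $D[W]$ is a clique.
\end{claim}

\begin{proof}[Proof of claim]
Suppose that $P=P_0$, and let $v_1\dots v_m$ be its image. By Claim~\ref{cl:dominate}, $v_mv_1$ is an arc. Hence every cyclic shift of $v_1\dots v_m$ is a copy of $P$, and each $v_i$ dominates the image by Claim~\ref{cl:dominate}.

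If $P\ne P_0$, then the image of the root dominates the other two vertices. Either of those can play the role of $p$, so they both dominate the image as well.
\end{proof}

\begin{claim}\label{cl:Z}
Every vertex of $Z$ lies in a clique of $D[W]$ of size $|P|$.
\end{claim}

\begin{proof}[Proof of claim]
Start an $f$-greedy run for $S$ at the given vertex. Embed the vertices of $P$ first, with $p$ last among them, and leave $\ell$ until the end. By Lemma~\ref{lem:embed}, the run fails at the image $x$ of $p$, its used set $X$ has size $s-1$, and $x\in Z$. As before, $N^+(x)=X\setminus\{x\}$.

By Claim~\ref{cl:clique}, it suffices to show that $P$ is mapped into $Z$. Suppose not, and consider the first step at which a vertex outside $Z$ is chosen. Let $X'\subseteq Z$ be the set used before this step, and let $v\in X'$ be the image of the parent. The greedy rule gives $N^+(v)\cap Z\subseteq X'$. Since $p$ comes last in $P$, we have $x\notin X'$, and so $X'\subseteq N^+(x)$. If $\tau$ is an early position of $x$, then
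\[z_v(\tau)=\tfrac12F_v(\tau)+F_{N^+(v)\cap Z}(\tau)<F_{X'}(\tau)\le z_x(\tau).\]
Thus $\sigma_v(\tau)<\sigma_x(\tau)=0$, contradicting $v\in W$.
\end{proof}

Call a clique of $D[W]$ \emph{large} if it is maximal and has at least $|P|$ vertices. We show that there is no arc between a large clique $C$ and a vertex $u\in W\setminus C$.

Suppose first that $vu$ is an arc with $v\in C$. Given any $v'\in C\setminus\{v\}$, we can embed $P$ by mapping $p$ to $u$, its parent to $v$, and the remaining vertices into $C$ so that $v'$ is used. By Claim~\ref{cl:clique}, $u$ is joined in both directions to $v$ and to $v'$. Hence $C\cup\{u\}$ is a clique, contradicting maximality. Suppose next that $uv$ is an arc with $v\in C$. Embed $P_0$ by mapping the root to $u$, the next vertex to $v$, and any remaining vertices into $C$. Claim~\ref{cl:dominate} gives an arc from $C$ to $u$, which we have just excluded.

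By Claim~\ref{cl:Z}, the large cliques cover $Z$. Let $u\in W\setminus Z$, and let $\tau$ be an early position of some $x\in Z$. Then $z_u(\tau)\ge\rho(\tau)=z_x(\tau)>0$, so $u$ has an out-neighbour in $Z$. By the previous paragraph, $u$ belongs to the large clique containing that neighbour. The large cliques therefore form the required partition of $W$.

Finally, every vertex of a large clique is the image of $p$ in some embedding of $P$ in $D[W]$. Claim~\ref{cl:dominate} and~\eqref{eq:degree} give $\sigma_u(1)=0$ for all $u\in W$.
\end{proof}

\section{Embedding out-trees with more colours}\label{sec:colours}

The two lemmas in this section are needed only for Theorem~\ref{thm:multi}. They allow us to eliminate the colours one at a time.

Let $T_i$ be an out-tree with $m_i\ge1$ arcs for each $i\in[k]$. Fix a digraph on a vertex set $V$, and a $k$-colouring of its arcs with no $T_i$ in colour $i$ for any $i$. For $I\subseteq[k]$, let $J_I(u)$ consist of $u$ and all vertices $v$ such that $uv$ is an arc with colour in $I$. A nonzero function $w:V\to[0,1]$ is \emph{$I$-light} if $w(J_I(u))\le1$ whenever $w(u)>0$. The constant function $1$ is $\emptyset$-light.

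Let $w$ be $I$-light with support $U$. For $i\in[k]\setminus I$ and $\theta\in[0,1]$, let $A(w,I,i,\theta)$ be the $U\times U$ matrix with entries
\[a_{uv}=\begin{cases}w(v)&\text{if $uv$ is an arc of colour $i$},\\ \theta\,w(v)&\text{if }v\in J_I(u),\\0&\text{otherwise.}\end{cases}\]

\begin{lemma}\label{lem:weighted}
Every $A(w,I,i,\theta)$-balanced pair $(F,\rho)$ has value at most $m_i-1+\theta$.
\end{lemma}

\begin{proof}
For $u\in U$, put $G_u=\sum_{v\in J_I(u)\cap U}w(v)F_v$. Then $G_u(1)\le1$, and $w(u)F_u[s,t]\le G_u[s,t]$ whenever $s\le t$.

An $f$-greedy run for $T_i$ in the digraph of colour $i$ on $U$ must fail, and its used set $X$ has size at most $m_i$. Take $x_0,\dots,x_r$ and $t_0,\dots,t_{r+1}$ from Lemma~\ref{lem:chain}. As in the proof of Lemma~\ref{lem:embed}, for $0\le j\le r$ we have
\[\rho[t_j,t_{j+1}]\le z_{x_j}[t_j,t_{j+1}]\le\theta\,G_{x_j}[t_j,t_{j+1}]+\sum_{v\in X\setminus\{x_j\}}w(v)F_v[t_j,t_{j+1}].\]
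Charge the first term on the right to $x_j$, and the term indexed by $v$ to $v$. For each $j$, a vertex $v\in X$ is charged at most $G_v[t_j,t_{j+1}]$, so its total charge is at most $1$. Since $F_{x_r}(t_r)=0$, the vertex $x_r$ is charged nothing for $j<r$, and so its total charge is at most $\theta$. Hence $\rho(1)\le|X|-1+\theta\le m_i-1+\theta$.
\end{proof}

\begin{lemma}\label{lem:remove}
If $w$ is $I$-light and $i\in[k]\setminus I$, then there is an $(I\cup\{i\})$-light function $w^*$ with $w^*(V)\ge w(V)/m_i$.
\end{lemma}

\begin{proof}
Let $U$ be the support of $w$, and use Proposition~\ref{prop:exist} to find an $A(w,I,i,1)$-balanced pair $(F,\rho)$. These functions are Lipschitz, and so are integrals of their derivatives. By Lemma~\ref{lem:weighted},
\[\int_0^1\Big(m_i\sum_{v\in U}w(v)F_v'(t)-w(V)\rho'(t)\Big)\,dt=w(V)\big(m_i-\rho(1)\big)\ge0.\]
Fix $t\in(0,1)$ at which all the derivatives exist and the integrand is nonnegative. If $F_u'(t)>0$, then $t$ is a position of $u$. In that case $\sigma_u'(t)=0$, which means that
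\begin{equation}\label{eq:rate}
\rho'(t)=\sum_{v\in J_{I\cup\{i\}}(u)\cap U}w(v)F_v'(t)\ge w(u)F_u'(t)>0.
\end{equation}
There is at least one such $u$, because $\sum_{v\in U}F_v'(t)=|U|$. We may therefore define $w^*(v)=w(v)F_v'(t)/\rho'(t)$ for $v\in U$, and $w^*(v)=0$ otherwise. By~\eqref{eq:rate}, $w^*$ is $(I\cup\{i\})$-light. The choice of $t$ gives $w^*(V)\ge w(V)/m_i$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
The lower bound was proved in the introduction. Consider a colouring of $\DK_N$, where $N\ge1$, with no red $S$ and no blue $T$. Let $R$ and $B$ be its red and blue spanning subdigraphs. Every entry of $A_R+A_B$ equals $1$. Proposition~\ref{prop:exist} gives an $A_R$-balanced pair $(F,\rho)$ with slacks $\sigma_u$. Lemma~\ref{lem:reverse} then gives an $A_B$-balanced pair of value $N-\rho(1)$ with slacks $\tilde\sigma_u(t)=\sigma_u(1-t)-\sigma_u(1)$. By Lemma~\ref{lem:embed},
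\begin{equation}\label{eq:values}
\rho(1)\le|S|-\tfrac32\qquad\text{and}\qquad N-\rho(1)\le|T|-\tfrac32.
\end{equation}
Adding these gives $N\le|S|+|T|-3$, which proves the upper bound.

Now suppose that neither tree is a star and that $N=|S|+|T|-3$. Both inequalities in~\eqref{eq:values} are equalities, so Proposition~\ref{prop:equality} applies to both colours. Let $W$ and $\tilde W$ be the resulting sets. If $u\in W$, then $\sigma_u(1)=0$, so $\tilde\sigma_u(t)=\sigma_u(1-t)\ge0$ for all $t$, and $u\in\tilde W$. If $u\in\tilde W$, then $\sigma_u(1)=-\tilde\sigma_u(1)=0$, and the same identity gives $u\in W$. Thus $W=\tilde W$.

So $W$ has a partition into red cliques with no red arcs between them, and a partition into blue cliques with no blue arcs between them. Take distinct vertices $u,v$ in one red clique, and a vertex $y\ne u$ in the blue clique containing $u$. Then $y$ lies outside the red clique of $u$, so $vy$ is blue. It follows that $v$ lies in the same blue clique as $y$ and $u$. This is impossible, because $uv$ is red.
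\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:asym}, we may assume that $T$ is a star, and it remains to decide whether $\DK_{2n-3}$ can be coloured with no monochromatic $T$. Identify its vertex set with $\mathbb Z_{2n-3}$.

If the root of $T$ is its centre, colour $uv$ red when $v-u\in\{1,\dots,n-2\}$ and blue otherwise. Every vertex has out-degree $n-2$ in each colour, so there is no monochromatic $T$. If $n$ is even, colour $uv$ red when $v-u\in\{\pm1,\dots,\pm(n-2)/2\}$ and blue otherwise. The underlying graph of each colour is $(n-2)$-regular, so again there is no monochromatic $T$.

Finally, let $n$ be odd and let the root be a leaf. Suppose that some colouring has no monochromatic $T$. Let $X$ be the set of vertices with red out-degree at least $n-1$, and let $Y$ be the corresponding set for blue. These sets are disjoint. All arcs entering a vertex of $X$ are blue, and all arcs entering a vertex of $Y$ are red. A vertex $v\notin X\cup Y$ has out-degree $n-2$ in each colour. In each colour, its in-neighbours must therefore be among its out-neighbours, so every arc entering $v$ has the same colour as its reverse.

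If $u\in X$ and $uv$ is red, then $vu$ is blue, and the previous paragraph forces $v\in Y$. Thus $X\ne\emptyset$ implies $|Y|\ge n-1$, and likewise $Y\ne\emptyset$ implies $|X|\ge n-1$. There are only $2n-3$ vertices, so $X=Y=\emptyset$. The red arcs now define an $(n-2)$-regular graph on $2n-3$ vertices. This is impossible, since both numbers are odd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $q=n-18d-4$. Form an in-tree $T^-$ from an arc $xy$ by adding $d+1$ leaves directed towards $x$ and $d$ leaves directed towards $y$. Both $x$ and $y$ have in-degree $d+1$. Let $T^+$ be the star with centre $z$ and $16d$ arcs directed away from $z$. Obtain $T$ by joining $y$ to $z$ with a directed path that has $q$ new internal vertices. Then $|T|=(2d+3)+q+(16d+1)=n$, and the maximum degree of $T$ is $16d+1$.

We first define a colouring $\Gamma$ of $\DK_{20d}$. Partition the vertices into $H=H_1\cup\dots\cup H_4$ and $L=L_1\cup\dots\cup L_4$, where $|H_i|=d$ and $|L_i|=4d$. Colour blue all arcs from $L$ to $H$ and, for each $i\in[4]$, all arcs from $H_i$ to $L_i$. Colour every other arc red. Each vertex has blue out-degree $4d$ and red out-degree $16d-1$, so there is no red $T^+$. Every blue arc has an end in $L$, and the vertices of $L$ have blue in-degree $d$, so there is no blue $T^-$.

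Now take disjoint sets $V_1,V_2,V_3$ of sizes $20d$, $2q$ and $20d$. Colour $V_3$ as in $\Gamma$, and colour $V_1$ as in $\Gamma$ with the colours exchanged. Colour $V_2$ as in the lower bound of Theorem~\ref{thm:asym}, so that it has no monochromatic directed path on $q+2$ vertices. For $i<j$, colour all arcs from $V_i$ to $V_j$ red and all arcs from $V_j$ to $V_i$ blue.

Suppose that there is a red copy of $T$. No red arc enters $V_1$ from outside, and $V_1$ has no red $T^-$, so the image of $y$ is not in $V_1$. No red arc leaves $V_3$, and $V_3$ has no red $T^+$, so the image of $z$ is not in $V_3$. The index of the part never decreases along a red arc. Hence the path from $y$ to $z$, which has $q+2$ vertices, is mapped into $V_2$, a contradiction. Exchanging the roles of $V_1$ and $V_3$ shows that there is no blue copy either. Therefore
\[\dr(T)\ge40d+2q+1=2n+4d-7.\]
For the last assertion, take $d=\lfloor(n-4)/18\rfloor\ge(n-21)/18$.
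\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Suppose first that a tournament on a set $V$ of $N\ge1$ vertices is coloured with no $T_i$ in colour $i$ for any $i$. Starting with the constant function $1$ and applying Lemma~\ref{lem:remove} once for each colour, we obtain a $[k]$-light function $w$ with $w(V)\ge N/(m_1\cdots m_k)$. Each pair of vertices spans exactly one arc, so
\[w(V)\ge\sum_{u\in V}w(u)\,w\big(J_{[k]}(u)\big)=\frac12w(V)^2+\frac12\sum_{u\in V}w(u)^2>\frac12w(V)^2.\]
Thus $w(V)<2$, and $N<2m_1\cdots m_k$.

Now let $k\ge2$, and suppose that $\DK_N$ has such a colouring. Put $I=[k]\setminus\{1,2\}$. Repeated use of Lemma~\ref{lem:remove} gives an $I$-light function $w$ with $w(V)\ge N/(m_3\cdots m_k)$. The $(u,v)$-entries of $A(w,I,1,\frac12)$ and $A(w,I,2,\frac12)$ add up to $w(v)$. By Proposition~\ref{prop:exist} and Lemma~\ref{lem:reverse}, these matrices have balanced pairs whose values add up to $w(V)$. Lemma~\ref{lem:weighted} gives
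\[w(V)\le\big(m_1-\tfrac12\big)+\big(m_2-\tfrac12\big),\]
and hence $N\le(m_1+m_2-1)\,m_3\cdots m_k$.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

Theorem~\ref{thm:main} settles Question~\ref{q:main} for out-trees and in-trees, and Theorem~\ref{thm:counter} rules out the bound $2n-2$ in general. We have not determined the directed Ramsey numbers of the remaining oriented trees.

\paragraph*{Arbitrary orientations}
Let $M(n)$ be the largest directed Ramsey number of an $n$-vertex oriented tree. Theorem~\ref{thm:counter} and the bound of Lu and Chen give $20n/9-12\le M(n)\le2^{26}(n-1)$ for $n\ge22$. We chose the sizes in our construction for simplicity, and the constant $20/9$ can be improved slightly by adjusting them.

\begin{question}
Does $M(n)/n$ converge, and if so, what is its limit?
\end{question}

\paragraph*{Trees of small degree}
In Theorem~\ref{thm:counter}, the lower bound exceeds $2n$ by an amount that grows linearly with the maximum degree. We do not know whether a larger excess is possible.

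\begin{question}
Is there a constant $C$ such that $\dr(T)\le2n+C\Delta$ for every $n$-vertex oriented tree $T$ with maximum degree $\Delta$?
\end{question}

\paragraph*{More colours}
For complete digraphs and $k\ge3$, we do not know whether Theorem~\ref{thm:multi} gives the right constant. Let $P$ be the directed path with $m$ arcs. Arrange $m$ copies of $\DK_m$ of colour $1$ in a row, and use colour $2$ for forward arcs and colour $3$ for backward arcs between them. Together with Theorem~\ref{thm:multi}, this gives
\[m^2+1\le\dr(P,P,P)\le2m^2-m+1.\]
It would be interesting to close this gap.

\end{document}
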